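# A Conformal Non-Gaussian Fixed Point for a Spin Coupled to Massless Bose Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The renormalization flows used in the spectral analysis of matter coupled to massless bosons converge to the free field when the coupling function is less singular than $|k|^{-1/2}$. We determine what happens at and slightly beyond this threshold for a degenerate level with non-commuting couplings, such as the SU(2)-symmetric spin-boson (Bose–Kondo) model. For a coupling function $g|k|^{-(1+\epsilon)/2}$ with small $\epsilon>0$ and $g>0$, a continuous renormalization flow converges to an interacting fixed point. All Schwinger functions of the spin have a scaling limit. This limit is universal, reflection positive, non-Gaussian and Möbius covariant, and its $\epsilon$-expansion converges. The spin autocorrelation decays like $t^{-\epsilon}$ for $\epsilon>0$ and like $1/\log t$ for $\epsilon=0$.

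## I Introduction

### I.1 Historical Context and the Problem

The spectral renormalization group of Bach, Fröhlich and Sigal [BFS] applies to coupling functions of size $|k|^{-1/2+\mu/2}$ with $\mu>0$. Bach, Ballesteros and Fröhlich [BBF] turned it into a continuous flow, closer to the formulation of Wilson and Kogut [WK], and proposed to study its fixed points and invariant manifolds. A smooth version is given in [BBG]. For $\mu>0$ the interaction dies out along the flow. Marginal problems ($\mu=0$) have been treated for a non-degenerate level protected by a symmetry [HH, BBKM] and for a free electron [Ch].

The central objects of [WK], however, are interacting fixed points, which produce new exponents and universal scaling limits. A degenerate level with non-commuting couplings is predicted to flow to such a fixed point when $\mu=-\epsilon$ is slightly negative [Se, SS, VBS, ZS]. The limit is expected to be a conformal line defect [CKMR]. We prove that this fixed point exists and attracts the physical model, and that its correlation functions are conformally covariant.

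### I.2 Description of the Main Results

**The Operators**

Let $T_1,\dots,T_m$ be linearly independent, traceless, Hermitian $d\times d$ matrices that do not all commute. Write $T\cdot x=\sum_a x_aT_a$. We assume the following symmetry.

> There is a compact group with an irreducible unitary representation $U$ on $\mathbb C^d$ and an orthogonal representation $R$ on $\mathbb R^m$, such that the linear maps $F:\mathbb C^m\to M_d(\mathbb C)$ with $F(R_\sigma x)=U_\sigma F(x)U_\sigma^*$ are exactly the multiples of $x\mapsto T\cdot x$.

Then $R$ has no invariant vector, and there are $\tau,\nu>0$ with
$$\sum_aT_a^2=\tau,\qquad \tfrac12\sum_a[T_a,[T_a,T\cdot x]]=\nu\,T\cdot x. \tag{I.1}$$
The main example is given by the three spin matrices of any spin $S\ge\frac12$, with $\tau=S(S+1)$ and $\nu=1$. Two Pauli matrices (the two-bath model) and the defining generators of SU($N$) are further examples.

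Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R^3;\mathbb C^m)$, with vacuum $\Omega$ and free Hamiltonian $H_f=d\Gamma(|k|)$. On $\mathbb C^d\otimes\mathcal F$ we consider
$$H=H_f-g\sum_aT_a\otimes\big(a_a^*(v)+a_a(v)\big),\qquad v(k)=\Big(\frac{\varrho(|k|)}{4\pi\,(1-\epsilon)!}\Big)^{1/2}|k|^{-(1+\epsilon)/2}.$$
Here $0\le\epsilon<\frac12$ and $x!=\int_0^\infty\omega^xe^{-\omega}d\omega$. The ultraviolet cutoff $\varrho\ge0$ is any bounded measurable function with $\int\omega\varrho(\omega)\,d\omega<\infty$ and $\varrho(\omega)=1+O(\omega)$ at zero. Since $v$ and $v/\sqrt{|k|}$ are square integrable, $H$ is self-adjoint on the domain of $H_f$ and bounded below. The imaginary-time covariance of the field is
$$C(t)=\int|v(k)|^2e^{-|k||t|}dk\sim|t|^{-2+\epsilon}\qquad(|t|\to\infty).$$

**The Schwinger Functions**

Let $\langle\cdot\rangle_\Omega\in M_d(\mathbb C)$ be the partial vacuum expectation. For $I=[t_-,t_+]$ and $t_1<\dots<t_n$ in $I$, put
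$$S^I_{a_1\dots a_n}(t_1,\dots,t_n)=\frac{\operatorname{tr}\langle e^{-(t_1-t_-)H}T_{a_1}e^{-(t_2-t_1)H}\cdots T_{a_n}e^{-(t_+-t_n)H}\rangle_\Omega}{\operatorname{tr}\langle e^{-|I|H}\rangle_\Omega},$$
and extend this symmetrically in the pairs $(a_i,t_i)$. We write $S_n^I[\psi]$ for its pairing with $\psi^{\otimes n}$, where $\psi\in C_c^\infty(\mathbb R;\mathbb C^m)$. The limit $I\uparrow\mathbb R$ describes the system at zero temperature. Fields and test functions are rescaled by
$$\psi_\ell(t)=\ell^{-1+\epsilon/2}\psi(t/\ell).$$

**The Renormalization Flow**

For a bounded set $I$, a bounded symmetric kernel $D$ and $\phi:I\to\mathbb C^m$, define
$$W_D(I;\phi)=\sum_{n\ge0}\sum_{a_1,\dots,a_n}\int_{\substack{t_1<\dots<t_n\\ t_i\in I}}T_{a_1}\cdots T_{a_n}\sum_\pi\prod_{\{i,j\}\in\pi}\delta_{a_ia_j}D(t_i,t_j)\prod_{i\text{ unpaired}}\phi_{a_i}(t_i)\,dt,$$
where $\pi$ runs over the partial pairings of $\{1,\dots,n\}$. The series converges absolutely, and
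$$\|W_D(I;\phi)\|\le\exp\Big(c\iint_{I^2}|D|+c\int_I|\phi|\Big).\tag{I.2}$$
An even function such as $C$ is identified with the kernel $C(s-t)$. The Dyson expansion and Wick's theorem give
$$\sum_n\frac1{n!}S_n^I[\psi]=\frac{\operatorname{tr}W_{g^2C}(I;\psi)}{\operatorname{tr}W_{g^2C}(I;0)}.\tag{I.3}$$

Fix a real even function $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac12,\frac12]$. For intervals $X$ with integer endpoints, the flow is
$$\mathbf Z_s(X;\phi)=\frac{W_{g^2\chi(\cdot/\ell)C}(\ell X;g\phi_\ell)}{W_{g^2\chi(\cdot/\ell)C}(\ell X;0)},\qquad\ell=e^s.\tag{I.4}$$
The denominator is a scalar by Schur's lemma. Thus $\mathbf Z_s$ is obtained by integrating out all bosons that live for a time less than $e^s$, rescaling, and normalizing.

In Section II we encode $\mathbf Z_s$ by its connected part $\mathbf K_s$, an element of a Banach space $\mathcal B$. The free fixed point is $0\in\mathcal B$, and $P\in\mathcal B$ denotes the linear coupling $\int T\cdot\phi$.

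**Main Results**

There is $\epsilon_0>0$, and for each cutoff $\varrho$ there is $g_0>0$, such that the following three theorems hold for all $0\le\epsilon\le\epsilon_0$ and $0<g\le g_0$.

**Theorem I.1 (The flow).** *$\mathbf K_s\in\mathcal B$ is well defined for all large $s$.*

*(a) If $\epsilon>0$, then $\mathbf K_s$ converges exponentially fast to a fixed point $K_*=(\epsilon/2\nu)^{1/2}P+O(\epsilon)$, which depends neither on $g$ nor on $\varrho$.*

*(b) If $\epsilon=0$, then $(2\nu s)^{1/2}\mathbf K_s\to P$.*

**Theorem I.2 (The scaling limit).** *The distributions $S_n=\lim_{I\uparrow\mathbb R}S_n^I$ exist and are translation invariant and reflection positive. If $\epsilon>0$, the limits*
$$S_n^*[\psi]=\lim_{\ell\to\infty}g^nS_n[\psi_\ell]$$
*exist for all $n$ and $\psi$, and have the following properties.*

*(a) They are reflection positive and independent of $g$ and $\varrho$.*

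*(b) They are Möbius covariant with scaling dimension $\epsilon/2$. That is, if $f\in\mathrm{PSL}(2,\mathbb R)$ and $f(\infty)\notin\operatorname{supp}\psi$, then*
$$S_n^*[f^*\psi]=S_n^*[\psi],\qquad f^*\psi=(f')^{1-\epsilon/2}\,\psi\circ f.$$

*(c) The function $(\epsilon/2\nu)^{-n/2}S_n^*[\psi]$ extends holomorphically to $|\epsilon|<\epsilon_0$. At $\epsilon=0$ its kernel is $d^{-1}\operatorname{tr}(T_{a_1}\cdots T_{a_n})$ for $t_1<\dots<t_n$.*

*(d) They are not Gaussian: some truncated function of order $n\ge3$ is nonzero.*

**Theorem I.3 (The spin autocorrelation).** *Let $G(t-s)=\sum_aS_{aa}(s,t)$. There is a positive measure $\mathfrak m$ on $[0,\infty)$ with $G(t)=\int e^{-Et}d\mathfrak m(E)$ for $t>0$. As $t\to\infty$,*
$$G(t)\sim\frac{\mathcal A_\epsilon}{g^2}\,t^{-\epsilon}\quad(\epsilon>0),\qquad\qquad G(t)\sim\frac{\tau}{2\nu g^2\log t}\quad(\epsilon=0).$$
*The amplitude $\mathcal A_\epsilon=\tau\epsilon/(2\nu)+O(\epsilon^2)$ is positive and independent of $g$ and $\varrho$. In both cases $\mathfrak m([0,E])\sim G(1/E)/\epsilon!$ as $E\downarrow0$.*

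The measure $\mathfrak m$ is the spectral measure of the spin. It has no atom at zero, so an arbitrarily weak coupling destroys the local moment.

**Remark I.4.** Our results require small $g$ and small $\epsilon$. Some restriction is expected to be necessary: simulations for spin $\frac12$ find a localized phase at large $g$, and no critical phase for $\epsilon\gtrsim0.35$ [WV].

### I.3 Comparison with Earlier Work

The one-loop beta function and the exponent $\epsilon$ were derived in perturbation theory in [Se, SS, VBS, ZS]. We know of no earlier proof of Theorems I.1–I.3. A hierarchical version of the fermionic Kondo model is analyzed in [BGJ].

Non-Gaussian fixed points have been constructed for classical long-range models [BMS, Sl] and for fermionic models [GK, GMR, GMRS]. Convergence of an $\epsilon$-expansion was proved for fermions in [GMR]. These works do not prove conformal invariance.

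We use several known ideas:

- renormalization of an impurity problem in imaginary time [AYH];
- polymer activities with Gaussian weights and finite-range covariances [BY, BMS];
- position-dependent couplings and cutoffs as a route to conformal invariance, as proposed in [ACG, Ab].

Unlike the flow of [BBF], ours is built from the semigroup $e^{-tH}$ and does not use the Feshbach–Schur map. Our normalization $\mathbf Z_s(X;0)=1$ is the counterpart of their normalization of the vacuum expectation value. We impose it on every interval at once. This makes the renormalization map strictly local and reduces its nonlinear estimates to the Schwarz lemma.

### I.4 Plan of the Paper

Section II introduces the function spaces, and Section III the renormalization map. In Section IV we expand this map and construct the fixed point. Section V studies its orbits. Section VI proves the main theorems, except for invariance under inversion, which is proved in Section VII.

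## II Function Spaces

### II.1 Notation and Fixed Parameters

In Sections II–IV, $\epsilon$ is complex with $|\epsilon|<\frac12$. The letter $c$ denotes constants that may change from line to line. An integer $L\ge16$ will be fixed in Section IV.1.

A *covariance* is an even, continuous, complex function $\Gamma$, supported in $[-L,L]$, with
$$|\Gamma|:=\sup_\omega(1+\omega^2)^2|\hat\Gamma(\omega)|<M.$$
The basic example is
$$\Gamma_*(t)=\big(\chi(t/L)-\chi(t)\big)|t|^{-2+\epsilon}.$$
Its derivatives of order at most four have $L^1$ norms bounded uniformly in $L$ and $\epsilon$. We can therefore fix $M$, independently of $L$, with $|\Gamma_*|\le M-2$. We set
$$\kappa=(32mM)^{-1},\qquad A=24^2,\qquad\lambda=L^{\epsilon/2}.$$

A *polymer* is an interval $X=[k,l]$ with integers $k<l$. Its length is $|X|$, and a *block* is a polymer of length one. On $H^1(X;\mathbb C^m)$ we use the norm $\|\phi\|_X^2=\int_X(|\phi|^2+|\phi'|^2)$. Rescaling gives
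$$\|\phi_L\|_{LX}\le L^{-1/4}\|\phi\|_X,\qquad\|(\phi_L)'\|_{L^2(LX)}\le L^{-5/4}\|\phi\|_X.\tag{II.1}$$

### II.2 Amplitudes and Activities

**Definition II.1.** An *amplitude* is a family of entire maps $Z(X;\cdot):H^1(X;\mathbb C^m)\to M_d(\mathbb C)$, indexed by polymers, with $Z(X;R_\sigma\phi)=U_\sigma Z(X;\phi)U_\sigma^*$. We put $Z([k,k])=1$. The *activity* $K$ of $Z$ is the family determined recursively by
$$Z(X)=\sum_{n\ge0}\ \sum_{X_1,\dots,X_n\subset X}K(X_1)\cdots K(X_n).\tag{II.2}$$
Here the $X_i$ have disjoint interiors and are listed from left to right.

The inverse of (II.2) is the formula for Boolean cumulants,
$$K(X)+1_{|X|=1}=\sum_{n\ge1}(-1)^{n-1}\sum_{X_1\cup\dots\cup X_n=X}Z(X_1)\cdots Z(X_n).\tag{II.3}$$
Define
$$|F|_X=\sup_\phi e^{-\kappa\|\phi\|_X^2}\|F(\phi)\|,\qquad\|K\|_{a}=\sup_Xa^{|X|}|K(X)|_X,\qquad\|K\|=\|K\|_A.$$
Let $\mathcal B$ be the Banach space of activities with $\|K\|<\infty$. Let $\mathcal B_h$ be the subspace of *homogeneous* activities, those invariant under integer translations. We define $P\in\mathcal B_h$ by $P(B;\phi)=\int_BT\cdot\phi$ on blocks and $P=0$ on longer polymers.

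We say that $Z$ is *cut* at the block $[j,j+1]$ if $Z([k,l])=Z([k,j])Z([j+1,l])$ whenever $k\le j<l$.

**Lemma II.2.** *(a) If $\|K\|_1\le1$, then $|Z(X)|_X\le3^{|X|}$. If $|Z(X)|_X\le a^{|X|}$ for all $X$, with $a\ge1$, then $|K(X)|_X\le(2a)^{|X|}$.*

*(b) $Z$ is cut at $B$ if and only if $K(X)=0$ for all $X\supset B$.*

*Proof.* The quantity $\|\phi\|_X^2$ is additive in $X$. The sums (II.2) and (II.3) have at most $3^{|X|}$ and $2^{|X|-1}$ terms, respectively. This gives (a).

In (b), the "if" part follows from (II.2). Conversely, suppose $Z$ is cut at $B$, and set $K(X)$ to zero for all $X\supset B$. The resulting amplitude is cut at $B$ and agrees with $Z$ on polymers not containing $B$. It therefore equals $Z$. ∎

We shall use the Schwarz lemma in the following form.

**(S)** *Let $F$ be holomorphic in variables $z_B$, indexed by the blocks $B\subset X$, and bounded by $c$ on the polydisc $|z_B|\le a$, where $a\ge1$. If $F$ vanishes whenever some $z_B=0$, then $\|F(1,\dots,1)\|\le ca^{-|X|}$.*

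### II.3 Gaussian Integration

Our covariances need not be positive definite, so we use complex fields.

**Lemma II.3.** *For each covariance $\Gamma$ there is a centered $\mathbb C^m$-valued Gaussian field $\zeta$, with $R$-invariant law, such that*
$$\mathbb E\,\zeta_a(s)\zeta_b(t)=\delta_{ab}\Gamma(s-t),\qquad\mathbb E\,e^{8\kappa\|\zeta\|_X^2}\le e^{|X|/4}.$$
*If $F$ is entire and $|F|_X<\infty$, then $\mathbb EF(\phi+\zeta)$ depends on $\zeta$ only through $\Gamma$, and it is holomorphic in $\Gamma$. The expectation of a product of two such functions factorizes if their polymers have distance at least $L$.*

*Proof.* Let $\hat q$ be an even measurable square root of $\hat\Gamma$. Put $\zeta_a=q*\xi_a$, where the $\xi_a$ are independent real white noises. Then $\|\zeta\|_X^2$ is a nonnegative quadratic form in $\xi$. Its eigenvalues satisfy $e_i\le M$ and $\sum_i e_i\le mM|X|/2$. Hence
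$$\mathbb Ee^{8\kappa\|\zeta\|_X^2}=\prod_i(1-16\kappa e_i)^{-1/2}\le e^{16\kappa\sum_i e_i}\le e^{|X|/4}.$$

Apply Cauchy's estimate to $z\mapsto F(\phi+z\zeta)$ on $|z|=2$. The $n$-th Taylor term is bounded by $2^{-n}|F|_Xe^{2\kappa\|\phi\|_X^2+8\kappa\|\zeta\|_X^2}$. The series can therefore be integrated term by term, uniformly in $\Gamma$. By Wick's theorem each integrated term is a polynomial in $\Gamma$, in which pairings of points at distance at least $L$ vanish. This proves the remaining claims. ∎

### II.4 Initial Activities

Let $h$ be a bounded function on $\mathbb R$, and let $D$ be a bounded symmetric kernel that vanishes for $|s-t|\ge1$. Write $(hDh)(s,t)=h(s)D(s,t)h(t)$. We denote by $K[h,D]$ the activity of the amplitude $W_{hDh}(X;h\phi)$. Its value on $X$ depends only on the restrictions of $h$ and $D$ to $X$.

**Lemma II.4.** *For every $M_0$ there is $h_1>0$ such that $K[h,D]$ is holomorphic and bounded in $\|\cdot\|_{2A}$ for $\|h\|_\infty<h_1$ and $\|D\|_\infty<M_0$. Moreover $\|K[h,D]\|\le c\|h\|_\infty$, and $K[h,D]=hP+O(h^2)$ for constant $h$.*

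*Proof.* By (I.2) there is $h_2>0$ such that $|Z(X)|_X\le2^{|X|}$ when $\|h\|_\infty\le h_2$. Then $|K(X)|_X\le4^{|X|}$.

Put $h_1=h_2/(8A)$, and multiply $h$ on each block $B$ by $z_B$, with $|z_B|\le8A$. If $z_B=0$, the amplitude is cut at $B$. Lemma II.2(b) and (S) give $\|K[h,D]\|_{2A}\le1$.

A bounded map into a space with a weighted supremum norm is holomorphic if its point evaluations are. The last two claims follow from the Taylor expansion at $h=0$. ∎

## III The Renormalization Map

Let $\mathcal U$ be the open unit ball of $H_0^1([-1,1];\mathbb C^m)$, with its elements extended by zero. For $\psi\in\mathcal U$ put $\zeta^\psi=\zeta+R_\sigma\psi$, where $\sigma$ is Haar distributed and independent of $\zeta$. The source $\psi$ will generate the Schwinger functions, and the average over $\sigma$ preserves the symmetry. By Lemma II.3,
$$\mathbb E\,e^{2\kappa\|\zeta^\psi\|_X^2}\le2^{|X|}.\tag{III.1}$$

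**Definition III.1.** For an activity $K$ with amplitude $Z$, let
$$Y(X;\phi)=\mathbb E\,Z(LX;\phi_L+\zeta^\psi),\qquad y(X)=Y(X;0).$$
By Schur's lemma $y(X)$ is a scalar. We define $\mathcal R_\Gamma^\psi(K)$ to be the activity of $Y(X;\phi)/y(X)$. We omit $\psi$ from the notation if $\psi=0$, and we omit $\Gamma$ if $\Gamma=\Gamma_*$.

**Theorem III.2.** *For $\|K\|<A^{-2L}$ we have $y(X)=\exp\sum_{X_1\subset X}u(X_1)$, with a scalar family $u=u^\psi_\Gamma(K)$. The maps $\mathcal R^\psi_\Gamma(K)$ and $u^\psi_\Gamma(K)$ are jointly holomorphic in $(\epsilon,\Gamma,\psi,K)$, vanish at $K=0$, and satisfy*
$$\|\mathcal R_\Gamma^\psi(K)\|_{2A}\le1,\qquad\|u^\psi_\Gamma(K)\|\le1.$$
*They are local: their values on $X$ depend only on $\psi|_{LX}$ and on the $K(X_1)$ with $X_1\subset LX$.*

*Proof.* Let $\overline{X_1}$ be the smallest polymer with $X_1\subset L\overline{X_1}$. Then $|\overline{X_1}|\le|X_1|/L+2$. For $|z_B|\le24^L$ put
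$$K_z(X_1)=K(X_1)\prod_{B\subset\overline{X_1}}z_B,\qquad\text{so that}\qquad\|K_z\|_a\le24^{2L}\|K\|_{24a}.\tag{III.2}$$
If $z_B=0$ for $B=[j,j+1]$, the amplitude of $K_z$ satisfies
$$Z(L[k,l])=Z(L[k,j])\,Z(L[j+1,l])\qquad(k\le j<l).$$
The two factors live at distance $L$, and at most one of them depends on $\psi$. By Lemma II.3, $Y$ is then cut at $B$.

*Step 1: integration.* If $\|K\|_1\le1$, then Lemma II.2(a), (II.1) and (III.1) give $|Y(X)|_X\le6^{L|X|}$. The activity of $Y$ is thus bounded by $12^{L|X|}$.

If $\|K\|_{24}\le24^{-2L}$, this bound applies to every $K_z$. By (S), the activity of $Y$ is then bounded by $2^{-L|X|}\le16^{-|X|}$.

*Step 2: normalization.* Keep the assumption $\|K\|_{24}\le24^{-2L}$. Let $k_0(X)$ be the activity of $Y$ at $\phi=0$. By (II.2),
$$y([k,l])=y([k,l-1])+\sum_{k\le j<l}y([k,j])\,k_0([j,l]).$$
Induction on $l$ shows that $y\ne0$ and that the ratios $q(k,l)=y([k,l])/y([k,l-1])$ satisfy
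$$|q(k,l)-1|\le\sum_{n\ge1}2^{n-1}16^{-n}<\tfrac12.$$
Hence $|y(X)|\ge2^{-|X|}$, and the activity of $Y/y$ is bounded by $(4\cdot6^L)^{|X|}\le12^{L|X|}$.

Using principal logarithms, put $u([k,l])=\log q(k,l)-\log q(k+1,l)$, with $q(l,l)=1$. Then $|u|\le2$, and the formula for $y$ follows by telescoping.

*Step 3: decay.* If $\|K\|<24^{-4L}=A^{-2L}$, then by (III.2) Step 2 applies to every $K_z$. When $Y$ is cut at $B\subset X$, so is $Y/y$, and the two logarithms in $u(X)$ cancel. A second application of (S) bounds both $\mathcal R^\psi_\Gamma(K)(X)$ and $u(X)$ by $2^{-L|X|}\le(2A)^{-|X|}$.

Holomorphy follows as in Lemma II.4. Locality holds by construction. ∎

For $K,\tilde K$ in the ball of half the radius, Cauchy's estimate gives
$$\|\mathcal R_\Gamma^\psi(K)-\mathcal R^\psi_\Gamma(\tilde K)\|_{2A}+\|u^\psi_\Gamma(K)-u^\psi_\Gamma(\tilde K)\|\le c\|K-\tilde K\|.\tag{III.3}$$

An *orbit* is a sequence $(K_n,\Gamma_n)_{n\ge0}$ with $K_{n+1}=\mathcal R_{\Gamma_n}(K_n)$. By Wick's theorem, an orbit starting at $K[h,D]$ has, for $n\ge1$, the amplitudes
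$$Z_n(X;\phi)=\frac{W_{h(D+\Gamma_{<n})h}(L^nX;h\phi_{L^n})}{W_{h(D+\Gamma_{<n})h}(L^nX;0)},\qquad\Gamma_{<n}(t)=\sum_{j<n}L^{j(\epsilon-2)}\Gamma_j(L^{-j}t).\tag{III.4}$$

## IV Analysis of the Renormalization Map

### IV.1 The Linearization

Let $\mathcal L$ be the derivative of $\mathcal R_\Gamma$ at $0$. Expanding Definition III.1 to first order gives
$$\mathcal LK(X;\phi)=\sum_{\overline{X_1}=X}\big[F_{X_1}(\phi_L)-F_{X_1}(0)\big],\qquad F_{X_1}(\phi)=\mathbb EK(X_1;\phi+\zeta).\tag{IV.1}$$
In particular $\mathcal LP=\lambda P$.

An activity is *localized at* a set $E\subset\mathbb R$ if it vanishes on all polymers disjoint from $E$. It is *localized* if this holds for some $E$ with at most four points.

**Lemma IV.1.** *With $c$ independent of $L$, $\epsilon$ and $\Gamma$:*

*(a) $\|\mathcal L\|\le cL^{1/4}$.*

*(b) $\|\mathcal LK\|\le cL^{-1/4}\|K\|$ if $K$ is localized.*

*(c) The operator $\bar{\mathcal L}$ induced on $\mathcal Q=\mathcal B_h/\mathbb CP$ has norm at most $cL^{-1/4}$.*

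*Proof.* Let $\|K\|=1$ and $\theta=2/A$. By (III.1), $\|F_{X_1}(\phi)\|\le\theta^{|X_1|}e^{2\kappa\|\phi\|^2_{X_1}}$. By Cauchy's estimate, subtracting the Taylor terms of degree less than $j$, for $j=1,2$, leaves a remainder bounded by
$$c\,\theta^{|X_1|}\|\phi\|_{X_1}^j\,e^{2\kappa\|\phi\|^2_{X_1}}.\tag{IV.2}$$
By (II.1), $2\|\phi_L\|_{LX}^2\le\frac12\|\phi\|_X^2$. Powers of $\|\phi\|_X$ are therefore absorbed by the weight in $|\cdot|_X$.

For $|X|\ge2$ we have
$$\sum_{\overline{X_1}=X}\theta^{|X_1|}\le c\,\theta^{L(|X|-2)}\le cA^{-|X|}.$$
By (II.1) and (IV.2), these polymers contribute at most $cL^{-1/4}$ to $\|\mathcal LK\|$.

Now let $X$ be a block. By Cauchy–Schwarz,
$$\sum_{X_1\subset LX}\theta^{|X_1|}\|\phi_L\|_{X_1}\le cL^{1/2}\|\phi_L\|_{LX}\le cL^{1/4}\|\phi\|_X.$$
This proves (a). If $K$ is localized, the factor $L^{1/2}$ is absent, which proves (b).

For (c), let $K$ be homogeneous and $X=[0,1]$. The remainders (IV.2) with $j=2$ contribute $O(L^{-1/2})$ in total, so only the terms of (IV.1) linear in $\phi_L$ are left.

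On $X_1=[i,i+p]$, replace $\phi_L$ by the constant $x_i=\int_i^{i+1}\phi_L$. The Poincaré inequality gives $\|\phi_L-x_i\|_{X_1}\le cp\|(\phi_L)'\|_{L^2(X_1)}$. By Cauchy–Schwarz and (II.1), the total error is $O(L^{1/2}L^{-5/4})$.

By the symmetry assumption and homogeneity, $DF_{X_1}(0)x_i=c_p\,T\cdot x_i$, with $|c_p|\le cp^{1/2}\theta^p$. What remains is
$$\sum_{i=0}^{L-1}T\cdot x_i\sum_{p\le L-i}c_p=\lambda\Big(\sum_{p\ge1}c_p\Big)P(X;\phi)+O\big(\max_i|x_i|\big).$$
Since $|x_i|\le L^{-1/4}\|\phi\|_X$, this proves (c). ∎

We fix $L$ so that $cL^{-1/4}\le\frac18$. By Theorem III.2 the derivative of $\mathcal R_\Gamma$ is close to $\mathcal L$ near $0$, uniformly in $\epsilon$ and $\Gamma$. Hence there is $0<\delta<\frac12A^{-2L}$ such that, for $\|K\|,\|\tilde K\|\le\delta$,
$$\|\mathcal R_\Gamma(K)-\mathcal R_\Gamma(\tilde K)\|\le\begin{cases}L^{1/2}\|K-\tilde K\|&\text{always},\\[2pt] \tfrac12\|K-\tilde K\|&\text{if }K-\tilde K\text{ is localized}.\end{cases}\tag{IV.3}$$

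### IV.2 The Cubic Term

Let $\Gamma=\Gamma_*$, and let $|\epsilon|$ be small. By Lemma IV.1(c), $\lambda$ is a simple isolated eigenvalue of $\mathcal L$ on $\mathcal B_h$. Its Riesz projection $K\mapsto\gamma(K)P$ is holomorphic in $\epsilon$. We identify $\mathcal Q$ with $\ker\gamma$.

Let $\Psi(w)=K[w,0]=wP+O(w^2)$. This is the activity of the ordered exponential $W_0(X;w\phi)$. Near $0\in\mathcal B_h$ we use the holomorphic coordinates
$$K=\Psi(w)+r,\qquad w\in\mathbb C,\quad r\in\mathcal Q.$$

There are two symmetries.

- The map $\phi\mapsto-\phi$ commutes with $\mathcal R_\Gamma$ and changes the sign of $w$.
- For real $\epsilon$ and real $\Gamma$, the map $K^\dagger(X;\phi)=K(-X;\overline{\phi(-\,\cdot)})^*$ commutes with $\mathcal R_\Gamma$ and conjugates $w$. We call $K$ *real* if $K^\dagger=K$.

**Lemma IV.2.** *In these coordinates $\mathcal R$ takes the form*
$$\begin{aligned}w'&=\lambda w-\beta_\epsilon w^3+O(|w|^4+|w|\|r\|+\|r\|^2),\\ r'&=\bar{\mathcal L}r+O(|w|^3+|w|\|r\|+\|r\|^2),\end{aligned}\tag{IV.4}$$
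*where $\beta_\epsilon=\beta+O(\epsilon)$ and $\beta=\nu\log L$.*

*Proof.* Apply (III.4) to $\Psi(w)$. To second order in $w$, the only contraction is a scalar independent of $\phi$, and it cancels against the denominator. Since $W_0(LX;w\phi_L)=W_0(X;\lambda w\phi)$, we get
$$\mathcal R(\Psi(w))=\Psi(\lambda w)+w^3V+O(w^4)$$
for some $V\in\mathcal B_h$, holomorphic in $\epsilon$. This gives (IV.4) with $\beta_\epsilon=-\gamma(V)$.

To compute $\beta_0$, take $\epsilon=0$. The coefficient of $w^3$ in $\mathcal R^n(\Psi(w))-\Psi(w)$ is
$$\sum_{j<n}\mathcal L^jV=-n\beta_0P+O(1).$$
We evaluate its part linear in a constant field $x$ on $[0,1]$, using (III.4) with $N=L^n$.

A contraction between $s<t$ cancels against the denominator unless the field $x/N$ is inserted between $s$ and $t$. In that case it leaves the matrix $\sum_aT_a(T\cdot x)T_a-\tau\,T\cdot x=-\nu\,T\cdot x$. Since $\Gamma_{<n}(t)=(\chi(t/N)-\chi(t))t^{-2}$, the result is
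$$-\nu\,T\cdot x\int_0^N\Big(1-\frac tN\Big)\,t\,\Gamma_{<n}(t)\,dt=-\nu\,T\cdot x\,\big(n\log L+O(1)\big).$$
Letting $n\to\infty$ gives $\beta_0=\nu\log L$. ∎

### IV.3 The Fixed Point

**Theorem IV.3.** *Near $w=0$ there are holomorphic functions*
$$\epsilon(w)=2\nu w^2+O(w^4),\qquad K_*(w)=\Psi(w)+\sum_{n\ge3}w^nV_n,$$
*such that $K_*(w)$ is a fixed point of $\mathcal R$ at $\epsilon=\epsilon(w)$. The function $\epsilon(w)$ is even, and real for real $w$. We have $K_*(-w)(X;\phi)=K_*(w)(X;-\phi)$, and $V_n$ is a polynomial in $\phi$ of degree less than $n$.*

*Proof.* By the implicit function theorem, the equation $r'=r$ has a unique small solution $r(\epsilon,w)=O(w^3)$. The equation $w'/w=1$ then reads
$$\lambda-1-\beta_\epsilon w^2+O(w^3)=0.$$
By the two symmetries, its left side is even in $w$ and real for real arguments. Solving for $\epsilon$ gives all claims except the last.

For the last claim we use induction on $n$. Consider the coefficient of $w^n$ in $\mathcal R(\Psi(w)+\sum_{j<n}w^jV_j)$. It has degree at most $n$ in $\phi$. A term has degree exactly $n$ only if it contains no $V_j$, no contraction, no correction from $1/y$ and no power of $\epsilon(w)$. These terms add up to the coefficient of $w^n$ in $\Psi(w)$.

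The fixed-point equation now shows that $(1-\mathcal L)V_n$ has degree less than $n$, where $\mathcal L$ is taken at $\epsilon=0$. Activities of degree less than $n$ form a closed $\mathcal L$-invariant subspace containing $P$. The Neumann series for $(1-\bar{\mathcal L})^{-1}$ shows that $V_n$ belongs to it. ∎

For small real $\epsilon\ge0$, let $w_*\ge0$ solve $\epsilon(w_*)=\epsilon$, and put $K_*=K_*(w_*)$.

## V Iterated Applications of the Renormalization Map

### V.1 The Generating Functional of an Orbit

Given an orbit, let $\zeta_j$ be independent fields with covariances $\Gamma_j$, and put $\zeta_{<J}=\sum_{j<J}(\zeta_j)_{L^j}$. For $J\ge1$ and $\psi\in\mathcal U$ define
$$\mathcal S_J(\psi)=\frac{\operatorname{tr}\mathbb E\,Z_0([-L^J,L^J];\psi+\zeta_{<J})}{\operatorname{tr}\mathbb E\,Z_0([-L^J,L^J];\zeta_{<J})},\tag{V.1}$$
where $\zeta_0,\zeta_1,\dots$ are integrated in this order. Let
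$$\Delta=\|\mathcal R^\psi_{\Gamma_0}(K_0)-\mathcal R_{\Gamma_0}(K_0)\|+\|u^\psi_{\Gamma_0}(K_0)-u_{\Gamma_0}(K_0)\|.$$

**Lemma V.1.** *There is $\delta_1\in(0,\delta)$ with the following properties. Call an orbit* small *if $\sup_j\|K_j\|\le\delta_1$.*

*(a) For a small orbit, $\mathcal S_J$ converges to a holomorphic function $\mathcal S$ on $\mathcal U$. Moreover $|\mathcal S|\le c$ and $|\mathcal S-\mathcal S_J|\le c\,2^{-J}\Delta$.*

*(b) Suppose a sequence of small orbits converges to a small orbit, in the sense that $K_0(X)$ converges for each $X$ and $\Gamma_j$ converges for each $j$. Then the functions $\mathcal S$ converge.*

*Proof.* Put $K_1^\psi=\mathcal R^\psi_{\Gamma_0}(K_0)$, and $K^\psi_{j+1}=\mathcal R_{\Gamma_j}(K_j^\psi)$ for $j\ge1$. Let $u_j^\psi$ and $u_j$ be the scalar families produced in the step from $j$ to $j+1$, with and without the source.

By locality, $K_j^\psi-K_j$ and $u_j^\psi-u_j$ are localized at $\{0\}$. By (III.3), $\Delta\le c\delta_1$. If $\delta_1$ is small enough, (IV.3) and (III.3) give inductively
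$$\|K_j^\psi-K_j\|\le2^{1-j}\Delta,\qquad|u_j^\psi(X)-u_j(X)|\le c\,2^{-j}A^{-|X|}\Delta\,1_{0\in X}.\tag{V.2}$$

Replacing $\psi$ by $R_\sigma\psi$ does not change (V.1). Each step of the renormalization map divides by one factor $y$, and the final amplitude equals $1$ at $\phi=0$. Therefore
$$\mathcal S_J(\psi)=\exp\sum_{j<J}\ \sum_{X\subset L^{J-1-j}[-1,1]}\big(u_j^\psi(X)-u_j(X)\big).$$
Define $\mathcal S$ by dropping both restrictions on the sums. For $j<J$, an omitted polymer containing $0$ has length greater than $J-j$. Thus (V.2) gives (a).

By locality, each summand depends continuously on finitely many $K_0(X)$ and $\Gamma_j$. Dominated convergence gives (b). ∎

### V.2 Switching Off the Coupling

Put $\delta_2=\delta_1/(2L^{1/2})$. Let $I$ be a union of at most two intervals, bounded or not. Let $K_n$ and $K_n^I$ be the orbits starting at $K[h,D]$ and $K[h1_I,D]$, with the same covariances.

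**Lemma V.2.** *If $\|K_0^I\|\le\delta_2$ and $\|K_n\|\le\delta_2$ for $n\le N$, then $\|K_n^I\|\le\delta_1$ for $n\le N$. If in addition $I\subset(-L^N,L^N)$, this bound holds for all $n$.*

*Proof.* Write $K_n^I=K_n^\circ+K_n^\partial$, where $K_n^\partial$ is the restriction of $K_n^I$ to the polymers that meet $L^{-n}\partial I$. By locality, $K_n^\circ(X)$ equals either $K_n(X)$ or $0$. It is nonzero only if $X\subset L^{-n}I$.

Thus $\|K_n^\circ\|\le\delta_2$ for $n\le N$. Under the additional assumption, $K_n^\circ=0$ for $n\ge N$. Since $K_n^\partial$ is localized, (IV.3) gives
$$\|K_{n+1}^I\|\le\|\mathcal R_{\Gamma_n}(K_n^\circ)\|+\tfrac12\|K_n^\partial\|\le\tfrac12\delta_1+\tfrac12\|K_n^I\|.$$
The claim follows by induction. ∎

### V.3 Homogeneous Orbits

**Theorem V.3.** *There are $\eta,\epsilon_0>0$ such that the following holds for $0\le\epsilon\le\epsilon_0$. Let $K_0\in\mathcal B_h$ and the $\Gamma_n$ be real, and assume*
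$$0<w_0\le\eta,\qquad\|r_0\|\le\eta w_0,\qquad|\Gamma_n-\Gamma_*|\le\eta2^{-n}.\tag{V.3}$$
*Then $\|K_n\|\le\delta_2/2$ for all $n$. Moreover:*

*(a) If $\epsilon=0$, then $2\beta nw_n^2\to1$ and $K_n=\Psi(w_n)+O(w_n^3)$.*

*(b) If $\epsilon>0$, then $\|K_n-K_*\|\le c\vartheta^n$, where $\vartheta=1-\beta w_*^2\in(\frac34,1)$. Two such orbits with all $\Gamma_n=\Gamma_*$ satisfy $\|K_n-\tilde K_n\|\le c\vartheta^n\|K_0-\tilde K_0\|$.*

*For fixed $\epsilon$, (a) and (b) are uniform when $w_0$ is bounded away from zero.*

*Proof.* We choose $\eta$ small, and then $\epsilon_0$ so small that $w_*\le\eta/2$. By Cauchy's estimate, replacing $\Gamma_*$ by $\Gamma_n$ adds $O(\eta2^{-n}\|K_n\|)$ to (IV.4). We claim that
$$0<w_n\le2\eta,\qquad\|r_n\|\le c_1\big(w_n^3+\eta(\tfrac23)^nw_n\big).\tag{V.4}$$
Assume this up to $n$. Since $\lambda=1+\beta w_*^2+O(w_*^4)$, we obtain
$$\frac{w_{n+1}}{w_n}=1+\beta(w_*^2-w_n^2)+O\big(w_n^3+w_*^3+\eta(\tfrac23)^n\big),\tag{V.5}$$
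$$\|r_{n+1}\|\le\tfrac14\|r_n\|+c_2\big(w_n^3+\eta2^{-n}w_n\big).$$
For small $\eta$, the constant $c_2$ does not depend on $c_1$, and the ratio (V.5) lies in $[0.99,1.01]$. With $c_1=\max(1,4c_2)$, the bound on $r_{n+1}$ follows.

If $w_n\ge\eta$, the ratio (V.5) is at most $1+O(\eta(\frac23)^n)$. Multiplying these bounds from the last time at which $w_j\le\eta$ gives $w_{n+1}\le2\eta$. This proves (V.4), and hence the bound on $\|K_n\|$.

(a) For $x_n=w_n^{-2}$, (V.5) becomes
$$x_{n+1}=x_n+2\beta+O\big(w_n+(\tfrac23)^nx_n\big).$$
This gives $x_n=O(n+1)$, so the last error term is summable. It follows that $x_n\to\infty$, and then that $x_n/n\to2\beta$. Now (V.4) gives $r_n=O(w_n^3)$.

(b) Let $n$ be so large that $(\frac23)^n\le w_*^3$. The ratio (V.5) is at least $1+cw_*^2$ if $w_n\le0.95w_*$. It is at most $1-cw_*^2$ if $w_n\ge1.05w_*$. After a bounded number of steps the orbit therefore stays in the convex set
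$$\mathcal N=\{w\in[0.9w_*,1.1w_*],\ \|r\|\le c_3w_*^3\}.$$
For a suitable constant $c_3$, this set also contains $K_*$. The remainders in (IV.4) are holomorphic, so on $\mathcal N$ we have
$$|\partial_ww'|\le1-1.4\beta w_*^2+O(w_*^3),\quad\|\partial_rw'\|=O(w_*),\quad\|\partial_wr'\|=O(w_*^2),\quad\|\partial_rr'\|\le\tfrac14.$$
In the norm $|w|+w_*^{1/2}\|r\|$, the map $\mathcal R$ therefore has Lipschitz constant at most $\vartheta$ on $\mathcal N$. The effect of $\Gamma_n-\Gamma_*$ is $O(2^{-n})$, and (IV.3) controls the initial steps. Both claims follow. ∎

## VI The Renormalization Flow and the Scaling Limit

### VI.1 Convergence of the Flow

*Proof of Theorem I.1.* Put
$$C_\ell(t)=\ell^{2-\epsilon}C(\ell t)=\frac1{(1-\epsilon)!}\int_0^\infty\omega^{1-\epsilon}\varrho(\omega/\ell)e^{-\omega|t|}d\omega.$$
We have $|\varrho(\omega)-1|\le c\omega$. Hence $C_\ell(t)-|t|^{-2+\epsilon}$ and its first four derivatives are $O(1/\ell)$ on $|t|\ge\frac12$. For $\ell_0\in[\ell_1,L\ell_1]$, choose
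$$h=g\ell_0^{\epsilon/2},\qquad D=\chi C_{\ell_0},\qquad\Gamma_n=\big(\chi(\cdot/L)-\chi\big)C_{\ell_0L^n}.$$
First take $\ell_1$ large, and then $g_0$ small. By Lemma II.4, $K_0=K[h,D]$ satisfies (V.3), uniformly in $\ell_0$ and $\epsilon$. Also $\|K[h1_I,D]\|\le\delta_2$ for every $I$.

The covariances telescope: $D+\Gamma_{<n}=\chi(\cdot/L^n)C_{\ell_0}$. A change of variables in (III.4) now shows that
$$K_n=\mathbf K_s\qquad\text{for }e^s=\ell_0L^n,\ n\ge1.$$
Theorems V.3 and IV.3 give the claims. ∎

### VI.2 The Schwinger Functions

*Proof of Theorem I.2, except for inversions.* Let $\ell=\ell_0L^n$, and let $I$ be a bounded interval. By Lemma V.2, the orbit $(K^I_{n+j},\Gamma_{n+j})_{j\ge0}$ is small. By (III.4) and (I.3), its functional (V.1) equals, for large $J$,
$$\frac{\operatorname{tr}W_{h^2C_{\ell_0}}(I;h\psi_{L^n})}{\operatorname{tr}W_{h^2C_{\ell_0}}(I;0)}=\sum_p\frac{g^p}{p!}S_p^{\ell_0I}[\psi_\ell].$$
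As $I\uparrow\mathbb R$, locality gives $K_n^I(X)=K_n(X)$ eventually, for each $X$. By Lemma V.1 the functionals converge boundedly on $\mathcal U$, so their Taylor coefficients converge.

Every test function is a multiple of some $\psi_\ell$ with $\psi\in\mathcal U$. Thus the $S_p$ exist, and
$$\sum_p\frac{g^p}{p!}S_p[\psi_\ell]=\mathcal S^{(\ell)}(\psi),\qquad\psi\in\mathcal U,\tag{VI.1}$$
where $\mathcal S^{(\ell)}$ is the functional of the orbit $(K_{n+j},\Gamma_{n+j})_{j\ge0}$. The uniform bound on $\mathcal S^{(\ell)}$ shows that the $S_p$ are tempered.

They are translation invariant because the limit exists along arbitrary intervals. For $I$ symmetric about $0$, the Osterwalder–Schrader form is a sum of squared norms in $\mathbb C^d\otimes\mathcal F$. Reflection positivity follows, and it passes to all our limits.

Now let $\epsilon>0$. By Theorem V.3(b) and Lemma V.1(b), $\mathcal S^{(\ell)}$ converges as $\ell\to\infty$ to the functional $\mathcal S_*$ of the constant orbit $(K_*,\Gamma_*)$. Since $(\psi_{\ell'})_\ell=\psi_{\ell\ell'}$, the limits $S_p^*[\psi]$ exist for all test functions and satisfy $S^*_p[\psi_{\ell'}]=S^*_p[\psi]$. This proves (a), and it proves (b) for affine $f$.

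For (c), the constant orbit of $K_*(w)$ is small for small complex $w$. By Lemma V.1(a), $\mathcal S_*$ is holomorphic in $(w,\psi)$. Count degrees in (V.1) as in the proof of Theorem IV.3. The coefficient of $w^p$ in $\mathcal S_J$ has degree at most $p$ in $\psi$, and its part of degree $p$ is that of $d^{-1}\operatorname{tr}W_0([-1,1];\psi)$. The same holds for $\mathcal S_*$.

Hence $w^{-p}S_p^*[\psi]$ is holomorphic in $w$, with the stated value at $0$. It is even by the symmetry $\phi\mapsto-\phi$. It is therefore holomorphic in $w^2$, and so in $\epsilon$. After decreasing $\epsilon_0$, this proves (c) for $\psi$ supported in $[-1,1]$. Scale invariance gives the general case.

For (d), the function $\log(d^{-1}\operatorname{tr}e^{zT_1})$ has a nonzero quadratic term and grows at most linearly for real $z$. It thus has a nonzero Taylor coefficient of some order $p\ge3$. By (c), the corresponding truncated function of $S^*$ is nonzero for small $\epsilon>0$. ∎

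### VI.3 The Spin Autocorrelation

*Proof of Theorem I.3.* For real $\varphi\in C_c^\infty(0,\infty)$ and $t\ge0$, put
$$G_\varphi(t)=\iint G(t+s+s')\varphi(s)\varphi(s')\,ds\,ds'.$$
By reflection positivity the matrices $(G_\varphi(t_i+t_j))$ are positive semidefinite. So $G_\varphi$ is log-convex. It is also polynomially bounded, and hence bounded.

By the Bernstein–Widder theorem [Wi], a bounded continuous function with this positivity property is completely monotone. Letting $\varphi$ tend to a delta function at zero shows that $G$ is completely monotone on $(0,\infty)$. Bernstein's theorem then gives the measure $\mathfrak m$.

If monotone functions converge as distributions to a continuous function, they converge pointwise. It therefore suffices to find the distributional scaling limit of $G$.

For $\epsilon>0$, the limit of $g^2\ell^\epsilon G(\ell\,\cdot)$ exists by Section VI.2. It is even and homogeneous of degree $-\epsilon$, so it equals $\mathcal A_\epsilon|t|^{-\epsilon}$. Theorem I.2(c) gives $\mathcal A_\epsilon=\tau\epsilon/(2\nu)+O(\epsilon^2)$.

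For $\epsilon=0$, the orbit in (VI.1) starts at $\Psi(w_n)+O(w_n^3)$. Since $\mathbb E\zeta^\psi=0$, the source has no effect to first order, so $\Delta=O(w_n^2)$. By Lemma V.1(a) and (III.4), for each fixed $J$,
$$\mathcal S^{(\ell)}(\psi)=1+\frac{w_n^2}{2d}\operatorname{tr}\Big(T\cdot\!\int\!\psi\Big)^2+O_J(w_n^3)+O(2^{-J}w_n^2),$$
uniformly on $\mathcal U$. Let first $n\to\infty$ and then $J\to\infty$. This shows that $w_n^{-2}g^2G(\ell\,\cdot)\to\tau$ as distributions on $(-2,2)$. By Theorem V.3(a), $w_n^{-2}\sim2\nu\log\ell$.

In both cases $G$ is regularly varying with index $-\epsilon$. The assertion about $\mathfrak m([0,E])$ is then Karamata's Tauberian theorem [Fe, XIII.5]. ∎

## VII Conformal Invariance

Let $\epsilon>0$. Every non-affine element of $\mathrm{PSL}(2,\mathbb R)$ is a composition of affine maps and one inversion. Theorem I.2(b) therefore follows from affine invariance and the next result.

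**Theorem VII.1.** *Let $0<p<1$ and $f(t)=-p/t$. If $\psi$ is supported in $\{p\le|t|\le1\}$ and $\psi,f^*\psi\in\mathcal U$, then $\mathcal S_*(f^*\psi)=\mathcal S_*(\psi)$.*

*Proof.* We construct a regularization that is exactly invariant under $f$, and show that it flows to the same fixed point. Fix $k\ge1$ and let $N>k$. Constants $c$ may depend on $k$, $p$ and $\epsilon$, but not on $N$.

*Step 1: an invariant regularization.* Put
$$I=\{pL^{N-k}\le|t|\le L^{N+k}\},\qquad f_N(t)=-pL^{2N}/t.$$
Then $f_N(I)=I$. Let $\alpha(t)$ be the point of $[pL^{-2k},1]$ nearest to $L^{-N-k}|t|$. Thus $\alpha(t)=L^{-N-k}|t|$ on $I$, and $\alpha$ has Lipschitz constant at most $L^{-N}$. Take $\Gamma_n=\Gamma_*$ for all $n$, and
$$h(t)=h_0\,\alpha(t)^{-\epsilon/2},\qquad D(s,t)=|s-t|^{-2+\epsilon}\big(\chi(s-t)-\chi(x)\big),\qquad x=\frac{|s-t|}{\sqrt{\alpha(s)\alpha(t)}}.$$
The kernel $D$ is bounded by $c$ and vanishes for $|s-t|\ge1$. For large $n$, the total kernel in (III.4), restricted to $I\times I$, is
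$$\tilde C(s,t)=h_0^2\,\frac{x^\epsilon(1-\chi(x))}{(s-t)^2}.$$

On $I\times I$, both $x$ and $ds\,dt/(s-t)^2$ are invariant under $f_N$. Also $h\circ f_N=(f_N')^{-\epsilon/2}h$ on $I$. Hence $f_N$ pulls $h\psi_{L^N}\,dt$ back to $h(f^*\psi)_{L^N}\,dt$.

The map $f_N$ is increasing on each component of $I$ and exchanges the two components. It therefore preserves cyclic order. By cyclicity of the trace,
$$\operatorname{tr}W_{\tilde C}(I;h\psi_{L^N})=\operatorname{tr}W_{\tilde C}(I;h(f^*\psi)_{L^N}).\tag{VII.1}$$

*Step 2: slowly varying data flow to $K_*$.* For a constant $a\in[pL^{-2k},1]$, let $K_n^a$ be the homogeneous orbit obtained by replacing $\alpha$ with $a$. By Lemma II.4 we can choose $h_0>0$, independent of $N$, so small that (V.3) holds for all $a$. We also require $\|K[h',D]\|\le\delta_2$ whenever $|h'|\le h$. Theorem V.3(b) gives
$$\|K_n^a-K_*\|\le c\vartheta^n,\qquad\|K_n^a-K_n^{a'}\|\le c\vartheta^n|a-a'|.\tag{VII.2}$$

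Let $K_n$ be the orbit of $K[h,D]$. We compare it with
$$\hat K_n(X)=K_n^{\alpha(L^n\min X)}(X),$$
which satisfies $\|\hat K_n\|\le\delta_2/2$ and $\|\hat K_n-K_*\|\le c\vartheta^n$.

Fix $X$ and put $a=\alpha(L^{n+1}\min X)$. On $L^{n+1}X$ we have $|\alpha-a|\le L^{n+1-N}|X|$. By (VII.2), the restrictions of $\hat K_n$ and $K_n^a$ to the polymers in $LX$ differ by at most $c\vartheta^nL^{n-N}|X|$ in norm. Locality and (III.3) give
$$|\mathcal R(\hat K_n)(X)-\hat K_{n+1}(X)|_X\le c\vartheta^nL^{n-N}|X|(2A)^{-|X|}.$$
In the same way, Lemma II.4 gives $\|K_0-\hat K_0\|\le cL^{-N}$.

By (IV.3), the errors $e_n=\|K_n-\hat K_n\|$ satisfy
$$e_{n+1}\le L^{1/2}e_n+c\vartheta^nL^{n-N}$$
as long as $e_n\le\delta_2/2$. Since $\vartheta L\ge2L^{1/2}$, induction gives $e_n\le c\vartheta^nL^{n-N}$. For $n\le N+k+1$ this is $O(\vartheta^N)$, so the induction closes when $N$ is large. We conclude that
$$\|K_n\|\le\delta_2\quad(n\le N+k+1),\qquad\|K_N-K_*\|\le c\vartheta^N.\tag{VII.3}$$

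*Step 3: closing the gaps at zero and infinity.* By (VII.3) and Lemma V.2, the orbit $(K^I_{N+j})_{j\ge0}$ is small. By (III.4) and (VII.1), its generating functional takes the same value at $\psi$ and at $f^*\psi$.

Let $I'=\{|t|\ge pL^{N-k}\}$. Lemma V.2 also gives $\|K_n^{I'}\|\le\delta_1$ for $n\le N$. For $n\ge N-k$, the difference $K_n^{I'}-K_n$ is localized at $\{0\}$. Applying (IV.3) $k$ times gives
$$\|K_N^{I'}-K_N\|\le2^{1-k}\delta_1.$$
By locality, $K_N^I(X)=K_N^{I'}(X)$ for $X\subset[-L^k,L^k]$.

Now let $k\to\infty$, and choose $N=N(k)$ so large that (VII.3) holds with $\|K_N-K_*\|\le1/k$. Then $K_N^I(X)\to K_*(X)$ for every $X$. By Lemma V.1(b), the generating functionals converge to $\mathcal S_*$. Each of them takes equal values at $\psi$ and $f^*\psi$, and therefore so does $\mathcal S_*$. ∎
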